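# On the velocity of the adiabatic piston beyond the Boltzmann equation: recollisions, long times, and the second order in the mass ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** A piston of mass $M$ separates two infinite ideal Maxwellian gases of unit-mass particles, with arbitrary densities and temperatures. The dynamics is Newtonian, with all recollisions and no velocity cutoff. Letting time tend to infinity first, we determine the velocity of the piston up to $o(M^{-2})$. It equals the prediction of the linear Boltzmann equation plus a recollision term of order $M^{-2}$. This term opposes the motion and vanishes only at equal pressures. The second-order kinetic formula is therefore mechanically correct if and only if the pressures are equal.

**Keywords:** Adiabatic piston; Rayleigh gas; Recollisions; Boltzmann equation.

## I. Introduction

An adiabatic piston is a wall without internal degrees of freedom which moves freely between two gases. Its mechanical description appears in Lieb's list of open problems [1]. In the simplest version the cylinder is infinite, the gases are ideal, and one asks for the velocity of the piston after a long time.

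Kinetic theory gives a detailed answer. Gruber and Piasecki [2] found that at equal pressures the piston drifts toward the hot gas, with a velocity of order $1/M$. Gruber and Frachebourg [3] derived the hierarchy of moment equations, continued the expansion to order $M^{-2}$, and compared it with simulations. Meurs, Van den Broeck and Garcia [4] went one order further, and unequal pressures were discussed in [5]. These calculations assume that the piston always meets unperturbed gas.

For Maxwellian gases this assumption is not exact. A particle whose velocity is within $M^{-1/2}$ of the piston's can be hit several times. Such particles arrive at a rate of order $1/M$ and each transfers a momentum of order $M^{-1/2}$. Their force is thus of order $M^{-3/2}$, larger than the second-order term of [3]. It is not clear beforehand that this term has a mechanical meaning.

The mechanical model is solvable for $M=1$ [6]. For large $M$, Holley [7], Dürr, Goldstein and Lebowitz [8], and Szász and Tóth [9] showed that recollisions in an equilibrium gas can be neglected at leading order, over times limited in terms of $M$. The closest result to ours is Chernov's [10], which builds on [11]. He proved the equal-pressure drift formula with error $O(M^{-2})$, for times up to any fixed power of $M$. He assumed particle speeds bounded away from zero and infinity, which suppresses recollisions and excludes Maxwellian gases.

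Here we remove the restrictions on velocities, times and pressures, and compute the term of order $M^{-2}$. The force of order $M^{-3/2}$ is cancelled by the absence of those particles which the piston has intercepted earlier. What remains is proportional to the slope of the Maxwellians at the velocity of the piston.

The main step shows that a slow particle can be replaced, uniformly in time, by a test particle which does not act on the piston. Two ideas are borrowed. Comparison with a Markov process driven by the fast particles comes from [7–9]. Tracing a particle backward through its bounces comes from the Vlasov description of a body in a free gas [11,12].

Sec. II gives the model and the theorem. Sec. III contains bounds valid for all times, and Sec. IV the moment equations. Real and test particles are compared in Sec. V. The velocity is computed in Sec. VI, and Sec. VII concludes.

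## II. Microscopical model

### A. Dynamics

We set $m=k_B=1$. The piston starts at rest at $X=0$. The initial data $z=(x,v)$ of the particles form a Poisson process of intensity $f(z)\,dz$, where $f=f_1(v)$ for $x<0$, $f=f_2(v)$ for $x>0$, and
$$f_i(v)=n_i(2\pi T_i)^{-1/2}e^{-v^2/2T_i},\qquad p_i=n_iT_i .$$
Colliding gas particles merely exchange velocities, so we let them cross. A collision with the piston, of velocity $V$, gives
$$V'=V+\alpha(v-V),\qquad v'=V-r(v-V),\qquad \alpha=\frac2{M+1},\quad r=1-\alpha .\tag{1}$$

The motion exists almost surely for all times. The speed of the piston never exceeds the largest initial speed of the particles it has met, and only finitely many particles have $|x|\le2|v|t$. Up to time $t$ the system is therefore a billiard in a polyhedral cone, which has finitely many collisions [13]. Simultaneous collisions have probability zero.

### B. Kinetic prediction and main result

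The Boltzmann equation describes the Markov process with generator
$$\mathcal LH(V)=\int k(V,v)[H(V')-H(V)]\,dv,\qquad k=(v-V)_+f_1(v)+(V-v)_+f_2(v).$$
Let $\mu_j(V)=\int k\,(v-V)^j dv$ for $j\ge-1$. Then $\mu_1=P_1-P_2$, where
$$P_1(V)=\int(v-V)_+^2f_1\,dv,\qquad P_2(V)=\int(V-v)_+^2f_2\,dv .$$
The function $\mu_1$ has a unique zero $W$, which has the sign of $p_1-p_2$. Put $F=f_1+f_2$. With all functions evaluated at $W$, define
$$g=2\mu_0,\qquad \theta=\frac{\mu_2}{2g},\qquad \beta=\frac{\mu_{-1}}g,\qquad \eta=5\beta\theta^2+\frac{\mu_3}{3g},$$
$$U_1=\beta\theta,\qquad U_2=\Big(\beta^2-\frac F{3g}\Big)\eta+\beta\Big(\frac{3\theta}4-\frac{F\theta^2}g\Big)-\frac{F'\theta^2}{4g}.\tag{2}$$
Sec. IV shows that the Boltzmann velocity to second order is $U_B=W+U_1\alpha+U_2\alpha^2$.

The correction involves one universal constant. Let $\xi$ be the stationary Ornstein–Uhlenbeck process $d\xi=-\xi\,dt+\sqrt2\,dB$, and let a wall move with velocity $\xi$. Take a point which reaches the wall from the left at time $0$, with velocity $v>\xi(0)$. Follow it backward in time, with elastic reflections on the wall. Let $D(v)\ge0$ be the sum of the sizes of its velocity jumps at the successive earlier bounces, and put
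$$c_*=E\int(v-\xi(0))_+^2\,D(v)\,dv .\tag{3}$$

**Theorem.** *One has $0<c_*<\infty$. For any fixed $n_1,n_2,T_1,T_2>0$, put*
$$U=U_B-c_*\,\alpha^2\,\frac{\theta^2}{g}\Big(\frac{f_1(W)}{T_1}+\frac{f_2(W)}{T_2}\Big)W .\tag{4}$$
*Then, as $M\to\infty$,*
$$\limsup_{t\to\infty}E\Big|\frac{X(t)}t-U\Big|=o(M^{-2}).\tag{5}$$
*If $p_1=p_2$, then $U=U_B$ and the error is $O(M^{-2.01})$.*

### C. Recollisions and shadows

Until the end of the proof we use the frame moving with velocity $W$. Thus $\mu_1(0)=0$, $\mu_1'(0)=-g$, and the $f_i$ are centred at $-W$. Arguments are written for left particles; the right side is their mirror image.

Let $A_+(t)$ and $A_-(t)$ be the supremum and infimum of $[X(t)-X(s)]/(t-s)$ over $0\le s<t$. Let $A=\max(A_+,-A_-)$, so that $A(t)\ge|V(t-)|$. We use three facts throughout.

1. A free trajectory reaching the piston at time $t$ has not met it before exactly when $v\notin[A_-,A_+]$. Given the past, the trajectories not yet met are still Poisson. First collisions therefore have intensity $k(V,v)1\{v\notin[A_-,A_+]\}\,dv\,dt$. We call $[A_-,A_+]$ the *shadow*. If a class of particles is prescribed, the same formula holds for the others.
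2. A recolliding particle has $v\in[A_-,A_+]$, because its last flight is a chord of the piston's path.
3. The velocity of a left particle decreases at each collision, so its path is concave.

For a process $Y\ge0$ write $\langle Y\rangle=\limsup_{t\to\infty}t^{-1}E\int_0^tY$. The *rate* of a nonnegative sum over collisions is defined in the same way. *Negligible* means $O(M^{-j})$ for every $j$. Constants $c,C$ do not depend on $M$, which is large. The time horizon $t_*$ is always large depending on $M$. We fix the scales
$$\sigma=\sqrt{\alpha\theta},\quad b=M^{-0.499},\quad u=M^{-0.8},\quad \ell=M^{0.05},\quad d=10b\ell,\quad L=M^3 .$$

A time is *calm* if $A\le b$. A particle is *slow* if its initial speed is at most $7b$, and *fast* otherwise. A recollision is *regular* if $|V|\le b$ just before it and also just before the first collision of the same particle.

Besides the functional central limit theorem for martingales [14], we use the following standard results.

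- Mecke's formula [15]: $E\sum_{z\in\omega}\Psi(z,\omega)=\int E\,\Psi(z,\omega\cup\{z\})f(z)\,dz$ for the Poisson configuration $\omega$.
- The maximal function $\mathcal MY(t)=\sup_{s<t}(t-s)^{-1}\int_s^t|Y|$ satisfies $\|\mathcal MY\|_2\le2\|Y\|_2$. For a measure $K$, the set of $t$ with $K(t,t']>\gamma(t'-t)$ for some $t'$ has length at most $K(\mathbb R)/\gamma$.
- The Hájek–Rényi inequality: if $Q$ is a martingale starting at $0$ and $\gamma>0$ is increasing, then $P(\sup|Q|/\gamma>1)\le C\int\gamma^{-2}\,dE Q^2$.

## III. Bounds valid for all times

### A. Large velocities

Over an infinite time the piston makes arbitrarily large excursions, and each leaves a shadow and a stream of reflected particles. We first show that these do not accumulate.

**Lemma 1.** *For every $j$, one has $E|V(t)|^j=o(t)$, and the following are negligible:*

*(a) $\langle(1+A)^j1\{A>b/2\}\rangle$;*

*(b) the rate of $\sum(1+|V|+|V'|)^j|v-V|$ over collisions with $\max(|V|,|V'|)>b/2$;*

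*(c) the rate of the same sum over irregular recollisions;*

*(d) the mean fraction of times within distance $M^j$ of a non-calm time.*

*Proof.* Put
$$P_0=P_1(0)=P_2(0),\qquad \psi=\max_i\log(P_0/P_i),\qquad \lambda=\sqrt M,\qquad b_0=\lambda^{-1}\log^2M .$$
The $P_i$ are convolutions of log-concave functions, so $\psi$ is convex. It equals $\log(P_0/P_1)$ for $V\ge0$ and $\log(P_0/P_2)$ for $V\le0$. The Gaussian tails give $\psi\asymp|V|(1+|V|)$ and $|\psi'|\asymp1+|V|$. Define the convex functions
$$\Phi_+(V)=\int_0^{\max(V,0)}e^{(\lambda+1)\psi},\qquad \Phi_-(V)=\int_{\min(V,0)}^0e^{(\lambda+1)\psi}.$$
Convexity of $\psi$ gives $\Phi_+(V)\le C\Phi_+'(V)/[\lambda(1+V)]$ for $V>0$.

*Increase of $\Phi_+$.* Only left particles increase $\Phi_+(V)$. By (1) and convexity, one collision increases it by at most
$$\alpha(v-V)\Phi_+'(V')\le2\alpha[\Phi_+(v)-\Phi_+(v')].$$
The right side telescopes along the history of a particle. Since $v'\le V$, all its recollisions together add at most $2\alpha\Phi_+(V)$, evaluated at its first collision. We charge this amount to the first collision.

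Let $V>0$ and $w=v-V$. Then $\Phi_+'(V')\le\Phi_+'(V)e^{C\lambda\alpha w(1+V+w)}$. Under the probability density proportional to $w^2f_1(V+w)$ on $w>0$, the variable $w(1+V+w)$ has an exponential moment bounded uniformly in $V$. The intensity of left first collisions is at most $C(1+V)P_1(V)$. Including the charges, the mean increase per unit time is therefore at most
$$\alpha P_0e^{\lambda\psi(V)}(1+C/\lambda).\tag{6}$$
For $V\le0$ it is at most $C\alpha$, since $V'>0$ requires $|V|\le v$ and $V'\le\alpha v$.

*Decrease of $\Phi_+$.* Let $V\ge b_0$. Define $a<0$ by $\psi(a)=\psi(V)+\epsilon_0\min(V,1)$, with $\epsilon_0$ a small constant. Then $|a|\asymp V$.

Suppose first that $A_-\ge a$. The right particles with $v=a-w$, $w>0$, are then outside the shadow. Each lowers $\Phi_+$ by at least
$$\Phi_+(V)-\Phi_+(V-\alpha w)\ge\alpha w\,\Phi_+'(V)\,[1-C\lambda\alpha w(1+V)].$$
(If $\alpha w\ge V$, the last bracket is negative.) Their intensity is at least $(w+V)f_2(a-w)\,dw$. Under both weights $w^2f_2(a-w)$ and $wf_2(a-w)$, the mean of $w(1+V)$ is bounded. As $P_2'(a)\ge cP_2(a)$, the mean decrease per unit time is at least
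$$\alpha\Phi_+'(V)P_2(a)(1+cV)(1-C/\lambda)=\alpha P_0e^{\lambda\psi(V)}e^{-\epsilon_0\min(V,1)}(1+cV)(1-C/\lambda).$$
For small $\epsilon_0$ this exceeds (6) by at least $c\alpha b_0e^{\lambda\psi(V)}$.

If instead $A_-<a$, then $e^{\lambda\psi(V)}\le e^{-\epsilon_0\log^2M}e^{\lambda\psi(A_-)}$.

*Summation.* Add the mirror estimates and put $\Phi=\Phi_++\Phi_-$. For a stopping time $\zeta\le t$ before which $V$ is bounded,
$$E\Phi(V(\zeta))+c\alpha b_0E\int_0^\zeta e^{\lambda\psi(V)}\le\Phi(V(0))+te^{C\log^2M}+C\alpha e^{-\epsilon_0\log^2M}\sum_\pm E\int_0^\zeta e^{\lambda\psi(A_\pm)} .$$
Jensen's inequality gives $e^{\lambda\psi(A_\pm)/2}\le\mathcal M e^{\lambda\psi(V)/2}$. By the maximal inequality the last term is absorbed on the left.

Now remove the stopping. We obtain $E\Phi(V(t))\le C_M(1+t)$, hence $E|V(t)|^j=o(t)$. We also obtain $\langle e^{\lambda\psi(A_\pm)}\rangle\le e^{C\log^2M}$, which proves (a) because $\lambda b=M^{0.001}$.

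By (6), the total variation of $\Phi_\pm(V)$ has rate at most $e^{C\log^2M}$. On at least a quarter of the interval between $V$ and $V'$ one has $|\Phi'|\ge e^{c\lambda\max(|V|,|V'|)}$. This proves (b).

For (c), it remains to treat recollisions with $|V|\le b$ of a particle whose first collision had piston velocity $|V_1|>b$. By monotonicity of its velocity, these have $\sum|v-V|\le4|V_1|$, and (a) applies.

For (d), suppose $A(t)>b$. If $|V|\le b$ on $[t-1,t]$, then $A>b$ on that whole interval. Otherwise either $|V|>b/2$ on the whole interval, or the collisions of (b) have $\sum|v-V|\ge1$ there. The fraction of unit intervals containing a non-calm time is thus negligible. ∎

### B. Typical velocities

A regular recollision has $|v|\le b$ and involves a slow particle. The regular recollisions of one particle have $\sum|v-V|\le4b$. First collisions of slow particles have rate at most $Cb^2$. With Lemma 1, the sum of $|v-V|$ over all collisions other than first collisions of fast particles has rate at most $Cb^3$.

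Let $Q$ be the compensated sum of $v-V$ over first collisions of fast particles. It is a martingale even when the slow particles are prescribed. At calm times its variance per unit time is $\mu_2(0)+O(b)$, and the compensator has density $-gV+O(b^2)$. Hence
$$dV=-\alpha gV\,dt+\alpha\,dQ+\alpha\,d\mathcal E,\qquad |d\mathcal E|\le Cb^2dt+dK .\tag{7}$$
The measure $K$ has rate at most $Cb^3$. It contains the contribution of the non-calm times and a mass $|v-V|$ at each collision not counted in $Q$. We also include in it the collisions of Lemma 1(b).

**Lemma 2.** *(a) $\langle V^6\rangle\le C\sigma^6$.*

*(b) If $t$ is uniform in $[0,t_*]$, the process $\tau\mapsto V(t+\tau/\alpha g)/\sigma$ converges in law to $\xi$, locally uniformly, as $M\to\infty$.*

*(c) Let $A_S(t)$ be the supremum of $|X(t)-X(s)|/(t-s)$ over $t-s\ge S/\alpha$. Then $\limsup_M\langle A_S\rangle/\sigma\to0$ as $S\to\infty$.*

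*Proof.* (a) For $|V|\le b$ one has $\alpha^{-1}\mathcal LV^6\le-cV^6+C\alpha^3$. Recollisions and the shadow change the growth rate of $\alpha^{-1}EV^6$ by $O(b^8)=o(\alpha^3)$. Average in time and use Lemma 1.

(b) In the scaled variables the martingale in (7) has small jumps, and its variance per unit time tends to $\mu_2(0)/g\theta=2$. The last term has mean variation $O(b^2/\sigma)\to0$. Apply the martingale limit theorem and solve (7) from a remote earlier time. By (a), the initial value is forgotten.

(c) Extend $V$ by zero to negative times, and let $\bar V$ be its average over the preceding time $\sqrt S/\alpha$. Comparing $X$ with its moving average and using the Cauchy–Schwarz inequality gives
$$A_S\le\mathcal M\bar V+CS^{-1/4}(\mathcal MV^2)^{1/2}.$$
By (a) and (b), $\limsup_M\langle\bar V^2\rangle/\sigma^2\le CS^{-1/2}$. The maximal inequality finishes the proof. ∎

Call $t\le t_*$ *steady* if
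$$|X(t')-X(t)|\le u(t'-t)+M^2\quad\text{for all }t'\in[t,2t_*].\tag{8}$$

**Lemma 3.** *The mean fraction of unsteady times is at most $Cb^3/u$. First collisions of slow particles at unsteady times have rate at most $M^{-1.69}$.*

*Proof.* If $|V(t)|\le b$, then $|V(t')|\le b+\alpha K(t,t']$, and (7) gives
$$g|X(t')-X(t)|\le2b/\alpha+Cb^2(t'-t)+2K(t,t']+|Q(t')-Q(t)| .$$
Apply the weak maximal inequality to $K$ and the Hájek–Rényi inequality to $Q$. Then (8) holds with $M^2/2$ in place of $M^2$, except on a mean fraction $Cb^3/u+C/(M^2u)$ of times.

A calm interval $[jM,(j+1)M]$ containing one such good time is entirely steady. So only a mean fraction $Cb^3/u$ of these intervals contains unsteady times.

In each interval, the number of slow first collisions at calm times is dominated by a Poisson variable of mean $CM^{0.002}$. Its excess over $M^{0.003}$ is negligible. The required rate is thus at most $CM^{-0.997}b^3/u=CM^{-1.694}$. ∎

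## IV. Equations for the moments

On polynomials, $\alpha^{-1}\mathcal L=\sum_{j\ge1}\alpha^{j-1}\mu_j(V)\partial^j/j!$. Give $V$ weight one and $\alpha$ weight two, and expand the $\mu_j$ at $0$. The part which preserves weight is $g(\sigma^2\partial^2-V\partial)$, and all other terms raise it. The Hermite polynomials $\sigma^jHe_j(V/\sigma)$ are eigenfunctions of this part, with eigenvalues $-gj$.

By induction on the weight, $V^j$ is therefore the sum of a unique formal series $x_j(\alpha)$ and an element of the range of $\alpha^{-1}\mathcal L$. The $x_j$ are the stationary moments of the hierarchy in [3]. Use $\mu_j'=-(j+1)\mu_{j-1}$ for $j\ge0$ and $\mu_{-1}'=-F$. Modulo $\alpha^3$, the first four equations give
$$gx_1=\mu_{-1}x_2-\tfrac13Fx_3-\tfrac1{12}F'x_4,$$
$$2gx_2=2\mu_{-1}x_3-\tfrac23Fx_4+\alpha(\mu_2+\tfrac32gx_2),$$
$$3gx_3=3\mu_{-1}x_4+3\alpha\mu_2x_1+\alpha^2\mu_3,\qquad x_4=3\alpha^2\theta^2 .$$
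Their solution is
$$x_3=\eta\alpha^2,\qquad x_2=\theta\alpha+\Big(\beta\eta+\frac{3\theta}4-\frac{F\theta^2}g\Big)\alpha^2,\qquad x_1=U_1\alpha+U_2\alpha^2 .$$

Stopping the induction for $j=1$ at weight four gives a polynomial $H=V/g+(\text{terms of weights }2,3,4)$ with
$$\alpha^{-1}\mathcal LH=-V+U_1\alpha+U_2\alpha^2+O(b^5)\qquad(|V|\le b).\tag{9}$$
For larger $|V|$ the error grows polynomially. Put $G=[H(V')-H(V)]/\alpha$. For $|V|,|v|\le b$,
$$G=(v-V)\,[g^{-1}+O(b)].\tag{10}$$

Write $[H(V(t))-H(V(0))]/\alpha$ as the sum of $G$ over all collisions, and compensate the first collisions. By Lemma 1 the boundary terms and the martingale are $o(t)$ in $L^1$. Hence, in $L^1$,
$$X(t)=(U_1\alpha+U_2\alpha^2)t+\Sigma_{\rm rec}-\Sigma_{\rm sh}+O(b^5t)+o(t),\tag{11}$$
where
$$\Sigma_{\rm rec}=\sum_{\text{regular recollisions}}G,\qquad \Sigma_{\rm sh}=\int_0^tds\int_{A_-}^{A_+}kG\,dv .$$

Lemma 1 and this argument apply also to the Markov process, with both $\Sigma$'s absent. Its long-time velocity in the original frame is thus $U_B+O(b^5)$. For the mechanical process we must evaluate their difference.

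## V. From real particles to test particles

### A. Test particles

Given the piston's path, the *test particle* with initial datum $z$ bounces by the second rule in (1) and does not act on the piston. Each bounce multiplies phase volume by $r^2$. If $(t,v)$ are the time and incoming velocity of the bounce which follows $j$ earlier ones, then
$$|v-V(t)|\,dv\,dt=r^{2j}dz .\tag{12}$$
Tracing backward shows that almost every $(t,v)$ comes from exactly one pair $(z,j)$, and that $j\ge1$ exactly in the shadow.

Since $r^{2M}\ge c$, test particles distributed as $f\,dz$ have phase density at most $C$ as long as they have made at most $M$ bounces. Their bounces then have density at most
$$C|v-V|\,dv\,dt .\tag{13}$$
These bounds hold for every path of the piston.

### B. Absorption of a small kick

A slow particle changes $V$ by much less than a typical one does. Its effect can be hidden in the randomness of the following collisions.

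**Lemma 4.** *Consider the Markov process with collision intensity $k(V,v)1\{|v|>7b\}$. Start two copies at the same position with velocities $V_0$ and $V_0+\kappa$, where $|V_0|\le b$ and $|\kappa|\le8\alpha b$. They can be coupled so that, except with probability $Cb\sqrt{(\log M)/\ell}$, both velocities stay within $u/4$ of $V_0$ on $[0,\ell]$, and the positions and velocities coincide at time $\ell$.*

*Proof.* First replace the intensity by $k(V_0,v)$. The collision times $t_j$ are then Poisson. The $w_j=v_j-V_0$ are independent with a common density $\chi$, and $Y=V-V_0$ jumps to $rY+\alpha w_j$. Except with negligible probability, $\alpha\sum|w_j|\le u/8$ and so $|Y|\le u/4$. Until this fails, the two intensities differ by at most $C(u+b^2)$ in $L^1$. The replacement thus costs probability $C\ell u$, which is within the stated bound.

Condition on the times. Except with negligible probability there are at most $C\ell$ of them, with at least $c\ell$ in each third of $[0,\ell]$.

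The vector $(Y(\ell),\ell^{-1}\int_0^\ell Y)$ is affine in the $w_j$. The coefficient of $w_j$ is $\alpha(1,1-t_j/\ell)+o(\alpha)$. The sums of these coefficients over the first and the last third have size $\asymp\alpha\ell$ and are uniformly transversal. The effect of $\kappa$ is therefore reproduced exactly by adding one constant to the $w_j$ of the first third and another to those of the last. Both constants are $O(b/\ell)$.

Since $|(\sqrt\chi)'(w)|\le C|w|^{-1/2}e^{-cw^2}$, a small shift $h$ satisfies
$$\int\big(\sqrt{\chi(w+h)}-\sqrt{\chi(w)}\big)^2dw\le Ch^2\log(1/|h|).$$
This squared Hellinger distance is subadditive over independent variables, and its square root bounds the total variation distance. The two final laws are thus within $C[\ell\,(b/\ell)^2\log M]^{1/2}$. Take a maximal coupling. ∎

### C. Adding one slow particle

Call a particle *active* if it is slow and has not collided, or if it has collided and now has speed at most $2b$. While $A\le2b$, the piston can be hit only by active particles and by fast particles arriving for the first time. A fast particle which meets a piston with $|V|\le2b$ leaves with speed above $2b$, so it is inactive.

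A time is *crowded* if an active particle is within distance $d$ of the piston. Let $q=\langle1\{\text{crowded}\}\rangle$.

Fix a slow datum $z$. We couple the system $\mathcal S$ with the system $\mathcal S^z$ in which $z$ is added. They have the same slow particles apart from $z$. They have the same history up to the time $t_1$ when $z$ first meets the piston.

At each bounce of $z$ we open a window of length $\ell$, in which the first collisions of fast particles are coupled by Lemma 4. Between windows these collisions are the same in both systems. We declare *failure* as soon as one of the following happens.

1. A time $t\ge t_1$ is not calm in $\mathcal S$.
2. The particle $z$ bounces at a time crowded in $\mathcal S$, or with $|v-V|<u$.
3. It bounces for the $M$-th time.
4. The coupling in a window is unsuccessful.
5. It has not escaped at time $t_1+L$. Escape means $x(t_1+L)<X(t_1)-2uL$.

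Without failure, the coupling ends at time $t_1+L$. A window once opened is always completed. After failure or the end of the coupling, the systems continue independently with their own conditional laws.

We check by induction over the windows that this construction is consistent. Outside the windows the pistons have the same position and velocity, and the active particles other than $z$ coincide. Inside a window, as long as the velocities stay within $u/4$ of $V_0$, both have modulus at most $2b$. Splitting any chord at window endpoints then shows that $A\le2b$ in both systems.

Consequently no fast velocity is shadowed, and no inactive particle returns. No other active particle reaches the piston in a window, since $9b\ell<d$. Nor does $z$, which leaves with velocity at most $V_0-u/2$. Each piston thus follows the process of Lemma 4 until its velocity leaves the allowed range, which is all that the coupling requires. Until failure, $z$ moves exactly as the test particle of $\mathcal S$.

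Call $z$ *lost* if it fails, or if $t_1$ is unsteady in either system. Put
$$\rho=\limsup_{t_*\to\infty}t_*^{-1}\int_{\rm slow}P(t_1\le t_*,\ z\text{ lost})\,f(z)\,dz .$$
By concavity, an escaped particle satisfies $x(t)<X(t_1)-2u(t-t_1)$ for $t\ge t_1+L$. If it is not lost, (8) keeps it farther than $d$ from the piston from then until time $2t_*$. A particle which is not lost therefore has exactly the collisions of its test particle up to that time.

The failures are estimated in $\mathcal S$, where (13) applies. Bounces of slow test particles at calm times have $|v|\le7b$, so those of index at most $M$ have rate at most $Cb^2$. Case 1 is negligible by Lemma 1. Cases 2, 3 and 4 have rates at most
$$C(b^2q+u^2),\qquad Cb^2/M,\qquad Cb^3\sqrt{(\log M)/\ell}.$$
Unsteady $t_1$ contribute at most $CM^{-1.69}$. This follows from Lemma 3, combined with (13) in $\mathcal S$ and with Mecke's formula in $\mathcal S^z$.

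In case 5 with $t_1$ steady, the piston and the concave path $x$ both stay within $2uL$ of $X(t_1)$ on $[t_1,t_1+L]$. On the middle third of this interval, therefore, $|v|\le12u$. At some multiple of $L/3$ the test particle thus lies within $4uL$ of the piston with speed at most $12u$. This region has phase volume $Cu^2L$, so the rate is at most $Cu^2$. Altogether,
$$\rho\le Cb^2q+M^{-1.52}.\tag{14}$$

### D. Crowded times

Eq. (14) bounds the loss by the crowding. We now bound the crowding by the loss. The idea is that a particle near the piston soon loses velocity, and this can happen only a limited number of times.

**Lemma 5.** $q\le C(bd+M^{-1}+M^{0.901}\rho)$.

*Proof.* Put $h=M^{-0.6}$ and $\Lambda=M^{0.8}$. Call $t$ *disturbed* if one of the following holds:

- $t<\Lambda$, or $[t-\Lambda,t+\Lambda]$ contains a non-calm time;
- $\alpha K(t-\Lambda,t+\Lambda]>h/4$;
- $V$ oscillates by more than $h$ on $[t-d/h,t]$.

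The first event has negligible frequency. The second has frequency at most $C\alpha\Lambda b^3/h\le C/M$. If neither occurs, the third requires fast first collisions with $\sum|v-V|\ge cM^{0.4}$ in a time $10M^{0.151}$, which is negligible. The mean fraction of disturbed times is therefore at most $C/M$.

Suppose a left particle with velocity $v(\cdot)$ is active and within $d$ of the piston at time $t$. We claim that, given the past and the slow particles,
$$P\big(t\text{ is disturbed, or }v(t-\Lambda)-v(t+\Lambda)\ge h\big)\ge c .\tag{15}$$

Assume neither alternative holds. If $v(t)<V(t)-3h$, then $V-v>h$ throughout $[t-d/h,t]$. The distance at time $t$ would exceed $d$, which is impossible. So $v(t)\ge V(t)-3h$, and
$$X(t+\Lambda)\ge x(t+\Lambda)\ge X(t)-d+(V(t)-4h)\Lambda .$$
Since $\alpha b\Lambda$ and $d/\Lambda$ are $o(h)$, Eq. (7) then gives
$$\frac1\Lambda\int_t^{t+\Lambda}\frac\alpha h\,[Q(s)-Q(t)]\,ds\ge-5 .$$
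Continue $Q$ after the first non-calm time following $t$ by a Brownian motion of variance $\mu_2(0)$ per unit time. As $\alpha^2\Lambda/h^2\to4$, the left side converges, uniformly in the past, to a nondegenerate Gaussian. The inequality thus fails with probability at least $c$, which proves (15).

Let $\pi_z(t)=1/N$ if $z$ is one of $N$ active particles within $d$ of the piston, and $\pi_z(t)=0$ otherwise. Then $\sum_z\pi_z=1\{\text{crowded}\}$.

Truncate the monotone function $v(\cdot)$ at $\pm8b$. Its decrease over $[t-\Lambda,t+\Lambda]$, integrated in $t$, is at most $32b\Lambda$. While the particle is active, the second alternative in (15) therefore holds for a total time at most $32b\Lambda/h=32M^{0.901}$. For any stopping time $\tau$ this gives
$$cE\int_\tau^{t_*}\pi_z\,dt\le32M^{0.901}P(\tau<t_*)+E\int_0^{t_*}\pi_z1\{\text{disturbed}\}\,dt .\tag{16}$$

Apply (16) in $\mathcal S^z$. Take $\tau$ to be the time of failure or, if the coupling ends without failure, the first later time at which $z$ is within $d$ of the piston. Then $\tau<t_*$ implies that $z$ is lost.

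Integrate over $f\,dz$. By Mecke's formula the last term of (16) contributes at most the fraction of disturbed times. Before $\tau$ and outside the windows, $z$ contributes as a test particle with at most $M$ bounces, which gives a rate at most $Cbd$. The windows add at most $Cb^2\ell\le Cbd$.

Finally, a fast particle can become active only if its first collision has $|V|>2b$. Such collisions have negligible rate, and (16) applies with $\tau$ equal to their times. ∎

Since $b^2M^{0.901}=M^{-0.097}$, Eq. (14) and Lemma 5 together give
$$\rho\le CM^{-1.52}.\tag{17}$$

### E. The recollision sum

Let $\Gamma(z)$ be the sum of $G$ over the regular recollisions of the real particle $z$ up to time $t_*$. Let $\Gamma^0(z)$ be the same sum for the test particle. Both are bounded by $Cb$, and both vanish unless $z$ is slow.

**Lemma 6.** $\displaystyle\limsup_{t_*\to\infty} t_*^{-1}E\Big|\Sigma_{\rm rec}-\int\Gamma^0f\,dz\Big|\le CM^{-2.019}$.

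*Proof.* A particle with a recollision between $t_1+L$ and $t_*$ is lost. We may therefore take both sums over $[t_1,t_1+L]$ and keep only complete blocks $t_1\in[jL,(j+1)L)$. The cost is $Cb\rho t_*+o(t_*)$.

Let $Y_j$ be the contribution of block $j$ to the difference. It is determined by the collision history $\mathcal F_{(j+2)L}$, and its second moment is bounded in $j$. Separating even and odd $j$ into two martingales gives
$$\sum_j\big[Y_j-E(Y_j\mid\mathcal F_{jL})\big]=o(t_*)\quad\text{in }L^2 .$$

Let $\varepsilon_j$ be the sign of $E(Y_j\mid\mathcal F_{jL})$. Adding a particle with $t_1\ge jL$ does not change it. Mecke's formula and the coupling give
$$E\big|E(Y_j\mid\mathcal F_{jL})\big|=\int E\Big[\varepsilon_j1\{t_1\in\text{block }j\}\big(\Gamma(z;\mathcal S^z)-\Gamma^0(z;\mathcal S)\big)\Big]f\,dz .$$
The integrand vanishes unless $z$ is lost. The sum over $j$ is thus at most $Cb\rho t_*+o(t_*)$, and (17) applies. ∎

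## VI. Long-time velocity of the piston

### A. Cancellation with the shadow

Let $v_j$ be the velocity of a left test particle after $j$ bounces. By (12), the left part of $\Sigma_{\rm sh}$ is
$$\int dz\sum_{j\ge1}r^{2j}f_1(v_j)\,G .$$

Its irregular terms are negligible. At non-calm times this is Lemma 1(a). The other irregular terms belong to particles whose first bounce had $|V_1|>b$ and $v_1\ge-b$. These particles have measure at most $CV_1^2\,dt_1$ and contribute at most $Cb$ each, so Lemma 1(a) applies again.

By Lemma 6, the left part of $\Sigma_{\rm rec}-\Sigma_{\rm sh}$ may now be replaced by
$$\int dz\sum_{\rm regular}\big[f_1(v_0)-r^{2j}f_1(v_j)\big]G .\tag{18}$$
The bracket equals
$$(1-r^{2j})f_1(v_0)+r^{2j}\big[f_1'(0)(v_0-v_j)+O(b^2)\big].$$

The piston velocities at successive bounces of a left particle decrease. Its regular terms are therefore $j=1,\dots,N$ for some $N$. The first part of the bracket contributes at most $Cb\min(N,M)/M$ per particle, which by (13) has rate $O(b^3/M)$.

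Using (10) and (12), we find that (18) equals, in $L^1$,
$$\frac{f_1'(0)}g\int_0^{t_*}I\,dt+O(b^5t_*),\qquad I(t)=\int(v-V)_+^2\,D(t,v)\,1\{\text{regular}\}\,dv .\tag{19}$$
Here $D(t,v)=v_0-v$ is the velocity lost earlier by the test particle which arrives at $(t,v)$.

### B. The universal constant

**Lemma 7.** *One has $0<c_*<\infty$, and*
$$\limsup_{t\to\infty}E\Big|t^{-1}\int_0^tI-c_*\sigma^4\Big|=o(\sigma^4).$$

*Proof.* Let $D^{J,S}$ be the part of $D$ due to those of the last $J$ bounces which occurred within time $S/\alpha$. Put
$$I^{R,J,S}=1\{|V|\le5R\sigma\}\int_V^{5R\sigma}(v-V)^2\min(D^{J,S},5R\sigma)\,dv .$$
Apart from irregular terms, which are negligible as above, $I^{R,J,S}\le I$.

To bound the difference, take a particle with $N\ge1$ regular terms. Let $V^*\le b$ be the largest $|V|$ at its first $N+1$ bounces. Then $|v_0|,\dots,|v_{N+1}|\le4V^*$, and $v_0-v_j\le5V^*$ for $j\le N$. The particle contributes at most $C(V^*)^2dz$ to $\int I\,dt$.

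By (13), the particles with $N\ge M$ contribute a rate at most $Cb^4/M=o(\sigma^4)$. For the others, (13) gives three bounds.

- If $V^*>R\sigma$, charge the particle to the bounce where $|V|=V^*$. The rate is at most $C\langle V^41\{|V|>R\sigma\}\rangle\le C\sigma^4/R^2$, by Lemma 2(a).
- If $V^*\le R\sigma$ and $N>J$, the rate is at most $CR^4\sigma^4/J$.
- If $V^*\le R\sigma$ and one of the $N$ flights lasts longer than $S/(J\alpha)$, that flight ends with $|v|\le A_{S/J}$. The rate is at most $CR^3\sigma^3\langle A_{S/J}\rangle$.

Every remaining particle is counted in full in $I^{R,J,S}$. By Lemma 2(c), $\sigma^{-4}\langle|I-I^{R,J,S}|\rangle\to0$ when $M,S,J,R$ tend to infinity in this order. The charging in the first bound, with $R=0$, also gives $\langle I\rangle\le C\sigma^4$.

Now $\sigma^{-4}I^{R,J,S}$ is a bounded functional of $r$ and of the scaled velocity on a bounded interval. We check that it is almost surely continuous at $r=1$ and at the path $\xi$.

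For a $C^1$ wall, Sard's theorem shows that the tangent lines form a null set. The map from $(t,v)$ to the corresponding line has Jacobian $|v-\xi(t)|$, and reflection preserves $dv\,dt$. By induction, all backward bounces are transversal for almost every $(t,v)$. By stationarity this holds at $t=0$, almost surely, for almost every $v$. For all but countably many $S$, almost no trajectory bounces at the endpoint of the interval. Finitely many transversal bounces depend continuously on $r$ and on the velocity path in the uniform norm, which gives the continuity.

Average over blocks of large fixed scaled length. Lemma 2(b) and the ergodic theorem for $\xi$ show that the time average of $\sigma^{-4}I^{R,J,S}$ converges in $L^1$ to its Ornstein–Uhlenbeck mean. These means increase to $c_*$, which is finite because $\langle I\rangle\le C\sigma^4$.

With positive probability, some past average of $\xi$ exceeds $\xi(0)$. Almost every $v$ between these two values has $D(v)>0$. Hence $c_*>0$. ∎

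### C. End of the proof

On the right side both $v-V$ and $v_0-v$ change sign, so its contribution is $c_*\sigma^4f_2'(0)/g$. Combine (11), Lemma 6, (19) and Lemma 7, and return to the original frame. We obtain (5) with
$$U=U_B+c_*\alpha^2\theta^2F'(W)/g .$$
Since $f_i'(W)=-Wf_i(W)/T_i$, this is (4).

If $p_1=p_2$, then $W=0$ and both derivatives vanish. Lemma 7 is not needed, and the error is $O(M^{-2.019}+b^5)$. This proves the theorem. ∎

### D. Two special cases

At equal pressures put $\Delta=\sqrt{T_2}-\sqrt{T_1}$ and $T_0=\sqrt{T_1T_2}$. Then
$$\theta=\frac{T_0}2,\qquad\beta=\frac{\sqrt{2\pi}\,\Delta}{4T_0},\qquad\eta=\frac{\sqrt{2\pi}\,\Delta\,T_0}{16},\qquad\frac Fg=\frac{\Delta^2+T_0}{2T_0^2}.$$
The mechanical velocity, in the sense of (5), is therefore
$$\frac{\sqrt{2\pi}}{4M}\,\Delta+\frac{\sqrt{2\pi}}{96M^2}\Big[(3\pi-16)\frac{\Delta^3}{T_0}-4\Delta\Big]+O(M^{-2.01}).\tag{20}$$
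Both terms agree with the Boltzmann expansion in Eq. (21) of [4], where the gases are labelled in the opposite order. The formula printed in [3] has $16-3\pi$ and $6$ in place of $3\pi-16$ and $4$.

For $T_1=T_2=T$, one has $\theta\to T/2$ and $F/g\to1/(2T)$ as the pressure difference tends to zero. The relative correction in (4) then becomes $-c_*\alpha^2/8\simeq-c_*/(2M^2)$, independently of density and temperature.

## VII. Conclusions

The long-time velocity of a heavy piston between infinite Maxwellian gases has been obtained from Newton's laws through order $M^{-2}$. The contributions of recollisions and shadows cancel at order $M^{-3/2}$, as a consequence of Liouville's theorem. At equal pressures they cancel at order $M^{-2}$ as well, because the Maxwellians are flat at zero velocity, and the two-term drift (20) follows. At unequal pressures the Boltzmann equation overestimates the speed by a term of exact order $M^{-2}$.

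Three questions are left open. The theorem confines $X(t)/t$, in mean, to within $o(M^{-2})$ of $U$, but does not show that it converges at fixed $M$. The constant $c_*$ is proved finite and positive, but we have no closed form for it. Finally, the finite cylinder, where every particle returns to the piston, is not treated.

## References

[1] E. H. Lieb, Physica A **263**, 491 (1999).

[2] Ch. Gruber and J. Piasecki, Physica A **268**, 412 (1999).

[3] Ch. Gruber and L. Frachebourg, Physica A **272**, 392 (1999); cond-mat/9904020.

[4] P. Meurs, C. Van den Broeck and A. Garcia, Phys. Rev. E **70**, 051109 (2004); cond-mat/0407180.

[5] Ch. Gruber and S. Pache, *The controversial piston in the thermodynamic limit*, cond-mat/0204220.

[6] J. Piasecki, J. Stat. Phys. **104**, 1145 (2001).

[7] R. Holley, Z. Wahrsch. verw. Geb. **17**, 181 (1971).

[8] D. Dürr, S. Goldstein and J. L. Lebowitz, Commun. Math. Phys. **78**, 507 (1981).

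[9] D. Szász and B. Tóth, Commun. Math. Phys. **111**, 41 (1987).

[10] N. Chernov, *On a slow drift of a massive piston in an ideal gas that remains at mechanical equilibrium*, cond-mat/0303395.

[11] N. Chernov, J. L. Lebowitz and Ya. G. Sinai, Russian Math. Surveys **57**, 1045 (2002).

[12] S. Caprino, C. Marchioro and M. Pulvirenti, Commun. Math. Phys. **264**, 167 (2006).

[13] Ya. G. Sinai, *Billiard trajectories in a polyhedral angle*, Russian Math. Surveys **33**(1), 219 (1978).

[14] J. Jacod and A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed. (Springer, 2003), Ch. VIII.

[15] G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge University Press, 2017), Ch. 4.
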